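\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\gE}{g_{\mathbb E}}
\newcommand{\madm}{m_{\mathrm{ADM}}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\tN}{\widetilde N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\jy}{\langle y\rangle}

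\begin{document}

\title{Global Minimality of Static Vacuum Extensions near Euclidean Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Bartnik's mass minimizer conjecture for nearly Euclidean domains in every dimension $n\ge3$. The static vacuum extension of such a domain has the least ADM mass among all horizon-free extensions, of arbitrary topology and curvature, and it is the only minimizer. An and Huang had shown that it minimizes in a $C^{2,\alpha}$-neighborhood of itself. As an application, we determine the Bartnik mass of small geodesic balls in a $3$-manifold through fifth order in the radius.
\end{abstract}

\maketitle

\section{Introduction}

Static vacuum metrics are the critical points of the ADM mass among scalar-flat metrics with prescribed boundary geometry. Bartnik conjectured that such a critical point is an absolute minimizer and computes his quasi-local mass. The second variation compares a static metric only with its neighbors, whereas the Bartnik mass is an infimum over manifolds of arbitrary topology and curvature. In this paper we make the global comparison for boundary data close to those of a Euclidean domain.

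Fix $n\ge3$, $\alpha\in(0,1)$, and $q\in(\frac{n-2}2,n-2)$. Let $\Omega\subset\R^n$ be a bounded domain with smooth connected boundary $\Sigma$, and put $M=\R^n\setminus\Omega$. \emph{Bartnik data} consist of a metric $\gamma$ and a function $H$ on $\Sigma$. We write $(\gamma_0,H_0)$ for the data induced by the Euclidean metric $\gE$. An \emph{extension} of $(\gamma,H)$ is a connected asymptotically flat manifold $(N,g)$ with one end and with boundary $\Sigma$, such that $g-\gE\in C^{2,\alpha}_{-q}$ and
\[
R_g\ge0,\qquad R_g\in L^1(N),\qquad g^\intercal=\gamma,\qquad H_g\le H.
\]
Mean curvatures are taken with respect to the normal pointing toward infinity. The topology of $N$ is unrestricted. A pair $(g,u)$ with $u\to1$ at infinity is \emph{static vacuum} if
\[
L_g^*u:=\nabla^2u-(\Delta u)g-u\Ric_g=0 .
\]

A compact manifold with $R\ge0$ that induces $(\gamma,H)$ on its boundary is called a \emph{fill-in}. Its Bartnik mass $m_B$ is the infimum of $\madm$ over the extensions that satisfy a no-horizon condition. We consider the condition of Bartnik~\cite{Bartnik89} and that of Bray~\cite{Bray}:
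\begin{itemize}
\item[(H)] The union of the fill-in and $N$ contains no horizon.
\item[(O)] $\Sigma$ is outward minimizing in $N$.
\end{itemize}
By a \emph{horizon} we mean the boundary of a bounded set $U$ of positive volume that minimizes perimeter among the sets agreeing with $U$ outside some neighborhood of $\partial U$. Where the metric is smooth, this is a stable minimal hypersurface, regular if $n\le7$. In particular, (H) holds if there are no closed minimal hypersurfaces.

\begin{Conjecture}[Bartnik~\cite{Bartnik89,Bartnik02}]\label{conj}
For a fill-in with $H>0$, the infimum $m_B$ is attained by a unique extension, and this extension is static vacuum.
\end{Conjecture}

Minimizers are static by the work of Corvino~\cite{Corvino} and Anderson--Jauregui~\cite{AJ}. The latter paper also shows that minimizers need not exist, so the problem is to find the data for which the conjecture holds. The infimum is known for Euclidean domains, by the positive mass theorem, and for round spheres in Schwarzschild space and for horizon data, by the Penrose inequality~\cite{HI,Bray,MS}. See~\cite{McCormick} for a survey.

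Static extensions of nearly Euclidean data were constructed in increasing generality in~\cite{Miao03,Anderson,AH22,AH}. An and Huang~\cite[Theorem~2]{AH} proved the following for every $\Omega$. If
\begin{equation}\label{eq:data}
\|\gamma-\gamma_0\|_{C^{2,\alpha}(\Sigma)}+\|H-H_0\|_{C^{1,\alpha}(\Sigma)}\le\epsilon
\end{equation}
and $\epsilon$ is small, then there is a static vacuum pair $(\bar g,\bar u)$ on $M$ with Bartnik data $(\gamma,H)$ and $\|(\bar g-\gE,\bar u-1)\|_{C^{2,\alpha}_{-q}}\le C\epsilon$. We call it \emph{the static extension}. They also proved that it minimizes the mass among extensions in a small $C^{2,\alpha}_{-q}$-neighborhood of $\bar g$~\cite[Theorem~3]{AH}.

Our first result removes this neighborhood. Some restriction on the competitors must remain, because $\Omega$ can be hidden behind a thin neck. We only require a lower bound for a capacity-type constant.

\begin{Definition}
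For an extension $(N,g)$, let $\kappa(g)$ be the largest constant such that
\[
\kappa(g)\int_\Omega z^2\,dx\le\int_\Omega|\partial z|^2\,dx+\int_N|\nabla z|_g^2\,d\mu_g
\]
for all compactly supported Lipschitz functions $z$ on $\Omega\cup_\Sigma N$.
\end{Definition}

\begin{Theorem}\label{Th:global}
For every $\kappa_0>0$ there is $\epsilon_0=\epsilon_0(\Omega,\alpha,q,\kappa_0)>0$ with the following property. Let $(\bar g,\bar u)$ be a static vacuum pair on $M$ with $\|(\bar g-\gE,\bar u-1)\|_{C^{2,\alpha}_{-q}}\le\epsilon_0$. Then every extension $(N,g)$ of the Bartnik data of $\bar g$ with $\kappa(g)\ge\kappa_0$ satisfies
\[
\madm(g)\ge\madm(\bar g).
\]
Equality holds if and only if there is an isometry $(N,g)\to(M,\bar g)$ that is the identity on $\Sigma$.
\end{Theorem}

The constant $\kappa$ is bounded below on any family of metrics on $M$ that are uniformly equivalent to $\gE$. Thus Theorem~\ref{Th:global} contains the local result of~\cite{AH} near Euclidean exteriors. More importantly, each of (H) and (O) bounds $\kappa$ from below for extensions of small mass. This gives Conjecture~\ref{conj} near Euclidean domains.

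\begin{Theorem}\label{Th:bartnik}
There is $\epsilon=\epsilon(\Omega,\alpha,q)>0$ such that the following hold.
\begin{enumerate}
\item Let $g_\Omega$ be a metric on $\overline\Omega$ with $R_{g_\Omega}\ge0$ and $\|g_\Omega-\gE\|_{C^{2,\alpha}}\le\epsilon$. Then its static extension satisfies \textup{(H)} and is the unique minimizer of the ADM mass among all extensions satisfying \textup{(H)}.
\item Suppose that $H_0>0$ and that $\Sigma$ is strictly outward minimizing in $\R^n$. Let $(\gamma,H)$ satisfy \eqref{eq:data} and admit a fill-in, of any topology. Then its static extension satisfies \textup{(O)} and is the unique minimizer of the ADM mass among all extensions satisfying \textup{(O)}.
\end{enumerate}
In both cases $m_B=\madm(\bar g)$, and uniqueness is up to isometries fixing $\Sigma$.
\end{Theorem}

Wiygul~\cite{Wiygul} computed the mass of the static extension of a small geodesic sphere; see also~\cite{HW}. This gave an upper bound for the Bartnik mass, and equality was expected~\cite[Section~4]{McCormick}. We confirm it.

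\begin{Corollary}\label{Co:small}
Let $p$ be a point of a smooth Riemannian $n$-manifold with $R\ge0$. Conjecture~\ref{conj} holds for all sufficiently small geodesic balls $B_r(p)$, under either \textup{(H)} or \textup{(O)}. If $n=3$, then
\[
m_B(B_r(p))=\frac{R}{12}\,r^3+\Big(\frac{|\Ric|^2}{72}-\frac{5R^2}{432}+\frac{\Delta R}{120}\Big)r^5+O(r^6),
\]
with the curvature terms evaluated at $p$.
\end{Corollary}

The proof of Theorem~\ref{Th:global} maps a competitor to $\R^n$ by $n$ asymptotically linear minimal graphs. By the identity of Schoen and Yau~\cite{SY81}, passing to a graph converts its second fundamental form into scalar curvature. Wang and Zhang~\cite{WZ} used such graphs, together with the positive mass theorem, to prove stability of that theorem in all dimensions. The idea of working only where the resulting map is nearly isometric appears in Dong--Song~\cite{DS}. Those arguments compare a manifold with Euclidean space, and they lose constants. To compare with $\bar g$ without loss, we iterate a weighted graph construction and then \emph{subtract} $\bar g-\gE$ from the metric wherever the map is nearly isometric. The resulting weighted manifold has mass proportional to $\madm(g)-\madm(\bar g)$. The static equation cancels the linear terms in its scalar curvature, and the graphs supply a coercive quadratic term.

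We do not determine whether every strictly stable static metric in the sense of~\cite{AH} is a global minimizer. Staticity and convexity of the boundary do not suffice; see Example~\ref{ex:ZV}. Nor does Theorem~\ref{Th:bartnik} cover the variant of (H) that forbids only minimal hypersurfaces contained in $N$.

\subsection*{Organization of the paper}
Section~\ref{se:prelim} collects the facts we need on weighted manifolds, graphs, and corners. Section~\ref{se:main} proves Theorem~\ref{Th:global}, assuming an existence theorem for weighted minimal graphs, which is proved in Section~\ref{se:graph}. Theorem~\ref{Th:bartnik} and Corollary~\ref{Co:small} are proved in Section~\ref{se:bartnik}.

\section{Preliminaries}\label{se:prelim}

We use the standard weighted H\"older spaces, and we write $r=|x|$, $\jy=(1+|y|^2)^{1/2}$, and $c_n=2(n-1)\omega_{n-1}$. Since $2q>n-2$, a vector field of size $O(r^{-2q-1})$ has no flux at infinity.

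\subsection{Weighted scalar curvature and mass}

Let $\tN$ be a connected manifold with one end and no boundary, with a metric $g$ and a measure $\mu=e^{-f}d\mu_g$ of class $C^{2,\alpha}$. On the end write $\mu=\varrho\,dx$. We call $(g,\mu)$ \emph{asymptotically flat} if $g-g_\infty$ and $\varrho-\varrho_\infty$ lie in $C^{2,\alpha}_{-q}$, for a constant metric $g_\infty$ and a constant $\varrho_\infty>0$. Set
\[
S(g,\mu)=R_g+2\Delta f-|\nabla f|^2,\qquad
\fm(g,\mu)=\lim_{r\to\infty}\int_{S_r}\big(-\varrho\,\partial_jg^{ij}-2g^{ij}\partial_j\varrho\big)\frac{x^i}{r}\,d\sigma_0 .
\]
These are Perelman's scalar curvature and, up to normalization, the weighted mass of~\cite{BO}. The vector field in parentheses has divergence $S\varrho+O(r^{-2q-2})$, so the limit exists when $S$ is integrable. If $g_\infty=\gE$, then $\fm(g,d\mu_g)=c_n\madm(g)$.

We use the positive mass inequality: \emph{a complete asymptotically flat manifold without boundary, with nonnegative integrable scalar curvature, has $\madm\ge0$.} See~\cite{SY79} for low dimensions, \cite{Witten} for spin manifolds, and~\cite{SY22,BW} for the general case. The conformal change in the next proof is from~\cite{LLS}.

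\begin{lemma}\label{le:pmt}
Let $(g,\mu)$ be asymptotically flat with $S=S(g,\mu)$ integrable. There is a Lipschitz function $w\ge0$, of class $C^2$ where it is positive, with $w-1\in C^{2,\alpha}_{-q}$ on the end and
\[
\int_{\tN}\big(3|\nabla w|^2+Sw^2\big)\,d\mu\le\fm(g,\mu).
\]
\end{lemma}

\begin{proof}
After a linear change of coordinates and a rescaling of $\mu$, we may assume $g_\infty=\gE$ and $\varrho_\infty=1$. If $\int(3|\nabla z|^2+Sz^2)\,d\mu<0$ for some compactly supported $z\in C^2$, take $w=|1+tz|$ with $t$ large.

Otherwise $\int(4|\nabla z|^2+Sz^2)\,d\mu\ge\int|\nabla z|^2d\mu$ for all such $z$. Hence $4\Div_\mu\nabla w=Sw$ has a solution with $w-1\in C^{2,\alpha}_{-q}$. Testing with $\min\{w,0\}$ and applying the strong maximum principle gives $w>0$. Then $S(g,w^2\mu)=0$ and
\[
\fm(g,w^2\mu)=\fm(g,\mu)-\int\big(4|\nabla w|^2+Sw^2\big)\,d\mu .
\]
Write $w^2\mu=e^{-f'}d\mu_g$ and $g'=e^{-2f'/(n-1)}g$. Then $R_{g'}=\frac1{n-1}e^{2f'/(n-1)}|\nabla f'|^2\ge0$ and $c_n\madm(g')=\fm(g,w^2\mu)$. The positive mass inequality completes the proof.
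\end{proof}

\subsection{Weighted minimal graphs}

For a function $\varphi$, put
\[
W=\sqrt{1+|\nabla\varphi|^2},\qquad X=\frac{\nabla\varphi}W,\qquad \cH(\varphi)=\Div_\mu X,\qquad \tilde g=g+d\varphi^2,\qquad A=\frac{\nabla^2\varphi}W .
\]
The following is a weighted form of the Schoen--Yau identity. Note that the measure is the same on both sides.

\begin{lemma}\label{le:SY}
For every $\varphi\in C^3$,
\begin{equation}\label{eq:SY}
S(\tilde g,\mu)=S(g,\mu)+|A|_{\tilde g}^2+|d\log W|_{\tilde g}^2+2\Div_\mu(\cH X)-\cH^2 .
\end{equation}
If $(g,\mu)$ is asymptotically flat, $\cH(\varphi)=0$, and $\varphi-\ell\in C^{3,\alpha}_{1-q}$ for an affine function $\ell$, then $\fm(\tilde g,\mu)=\fm(g,\mu)$.
\end{lemma}

\begin{proof}
The graph of $\varphi$ in $\tN\times\R$ has unit normal $\nu=X-W^{-1}\partial_t$ and weighted mean curvature $\cH$. Write $\Ric_f=\Ric+\nabla^2f$, and let $\widetilde\Delta_f$ be the drift Laplacian of $(\tilde g,f)$. The Gauss equation gives
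\[
S(\tilde g,e^{-f}d\mu_{\tilde g})=S(g,\mu)-2\Ric_f(\nu,\nu)-|A|^2+\cH^2 .
\]
Since $\mu=W^{-1}e^{-f}d\mu_{\tilde g}$,
\[
S(\tilde g,\mu)=S(\tilde g,e^{-f}d\mu_{\tilde g})-2W\widetilde\Delta_fW^{-1}+|d\log W|_{\tilde g}^2 .
\]
Invariance under vertical translation gives
\[
\big(\widetilde\Delta_f+|A|^2+\Ric_f(\nu,\nu)\big)W^{-1}=-W^{-1}X(\cH).
\]
These three identities imply \eqref{eq:SY}.

Next, $\tilde g^{ij}=g^{ij}-X^iX^j$ and $\partial_j(\varrho X^j)=0$. So the vector fields defining the two masses differ by
\[
\varrho\,(X^j\partial_jX^i-X^i\partial_jX^j)=\varrho_\infty\,\partial_j\big(X_\infty^jX^i-X_\infty^iX^j\big)+O(r^{-2q-1}),
\]
where $X_\infty=\lim X$. The divergence of a skew tensor has zero flux.
\end{proof}

\begin{theorem}\label{th:graph}
There is $\theta=\theta(n)>0$ such that the following hold.
\begin{enumerate}
\item[(a)] For every asymptotically flat $(g,\mu)$ and every linear function $\ell$ with $|d\ell|_{g_\infty}=\theta$, there is a solution $\varphi$ of $\cH(\varphi)=0$ on $\tN$ with $\varphi-\ell\in C^{3,\alpha}_{1-q}$.
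\item[(b)] On $\R^n$, for $(g,\mu)$ close in $C^{2,\alpha}_{-q}$ to a constant pair, $\varphi-\ell$ can be chosen to depend smoothly on $(g,\mu,\ell)$ and to vanish when the pair is constant.
\end{enumerate}
\end{theorem}

We postpone the proof to Section~\ref{se:graph}. Suppose that $g_\infty=\gE$ and $\mu=v\,d\mu_g$, where $v>0$ solves
\begin{equation}\label{eq:v}
2\Delta_gv=Vv,\qquad v\to1,
\end{equation}
for a compactly supported $V\in C^{0,\alpha}$. Put $g_0=g$. For $a=1,\dots,n$, let $\varphi^a$ be the solution for $(g_{a-1},\mu)$ with $\ell=\theta x^a$, and put $g_a=g_{a-1}+(d\varphi^a)^2$. We call
\[
F=\theta^{-1}(\varphi^1,\dots,\varphi^n):\tN\to\R^n
\]
the \emph{graph map}. It is proper, and it is an asymptotically flat chart near infinity. Since $S(g,\mu)=R_g-2v^{-1}\Delta v+|\nabla\log v|^2$, Lemma~\ref{le:SY} gives
\begin{equation}\label{eq:onshell}
S(g_n,\mu)=R_g-V+e,\qquad \fm(g_n,\mu)=c_n\madm(g)-\int_{\tN}Vv\,d\mu_g,
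\end{equation}
where
\[
e=|\nabla\log v|_g^2+\sum_{a=1}^n\big(|A_a|_{g_a}^2+|d\log W_a|_{g_a}^2\big).
\]
The mass formula holds in the original chart and also in the chart $F$.

On the open set $\cU$ where $dF$ is invertible, we use $y=F$ as local coordinates, and $dy$ denotes the pullback of Lebesgue measure. Let $G$ be the matrix of $g$ in these coordinates, and set
\[
\Theta=(G,v),\qquad\Theta_0=(\gE,1),\qquad\varrho(\Theta)=v\sqrt{\det G}.
\]
The set $\{|\Theta-\Theta_0|\le\frac12\}\subset\cU$ is closed in $\tN$, because $G^{ab}=\langle dF^a,dF^b\rangle_g$ is continuous on $\tN$.

Since $\varphi^a=\theta y^a$, we have $e\,\varrho(\Theta)=Q_\Theta(\partial\Theta)$ for a quadratic form $Q_\Theta$ depending smoothly on $\Theta$. \emph{This form is positive definite.} Indeed, suppose that $e=0$ at a point. Then $\partial v=0$ there. The vanishing of $A_a$ shows that $g_a$ and $g_{a-1}$ have the same Christoffel symbols at that point. By induction $\nabla_g^2y^a=0$ for every $a$, so $\partial G=0$.

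\subsection{Smoothing a corner}

The next lemma is a one-sided version of the constructions in~\cite{Miao02,BMN}.

\begin{lemma}\label{le:corner}
Let $(\Omega',g_-)$ be a compact $C^{2,\alpha}$ Riemannian manifold with Bartnik data $(\gamma,H)$, and let $(N,g)$ be an extension. On $\tN=\Omega'\cup_\Sigma N$ there are $C^{2,\alpha}$ metrics $g^{(j)}$ that equal $g_-$ on $\Omega'$ and equal $g$ on $N$ outside a collar of width $1/j$. They are uniformly Lipschitz, converge uniformly to the glued metric, and have scalar curvature bounded below independently of $j$.
\end{lemma}

\begin{proof}
Glue using $C^{3,\alpha}$ collar coordinates in which $\partial_t$ is the unit normal along $\Sigma$ for both metrics, with $t>0$ in $N$. Extend $g_-$ to small $t>0$. Then $g-g_-=tk+O(t^2)$ with $\tr_\gamma k=2(H_g-H)\le0$.

Fix a smooth convex function $\Lambda$ that vanishes near $0$ and equals $s-1$ for $s\ge2$. Fix a cutoff $\eta_0$ that vanishes on $[0,\frac12]$ and equals $1$ on $[1,\infty)$. Put
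\[
\beta(t)=j^{-2}\big(\Lambda(j^2t)+\eta_0(jt)\big),\qquad g^{(j)}=g_-+\frac{\beta(t)}t\,(g-g_-).
\]
For large $j$ we have $0\le\beta\le t$, $|\beta'|+|t\beta''|\le C$, and $\beta''\ge-C$. Also $\beta=t$ for $t\ge1/j$. All derivatives of $g^{(j)}$ of order at most two are uniformly bounded, except for $\partial_t^2g^{(j)}=\beta''k+O(1)$. Hence $R_{g^{(j)}}=-\beta''\tr_\gamma k+O(1)\ge-C$.
\end{proof}

\section{Proof of Theorem~\ref{Th:global}}\label{se:main}

In this section $C$ and $c$ denote positive constants depending only on $\Omega,\alpha,q,\kappa_0$, and $\epsilon=\epsilon_0$ is chosen small in terms of them. Extend $(\bar g,\bar u)$ to $\R^n$, keeping the bound $C\epsilon$ in $C^{2,\alpha}_{-q}$. Then $R_{\bar g}$ and $L^*_{\bar g}\bar u$ vanish outside $\Omega$, but have no sign in $\Omega$.

Apply Lemma~\ref{le:corner} to $(\Omega,\bar g)$ and $(N,g)$. Until Section~\ref{se:end} we write $g$ for $g^{(j)}$, with $j$ large. The mass is unchanged, and $o(1)$ refers to $j\to\infty$. The hypothesis on $\kappa$ gives
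\begin{equation}\label{eq:kappa}
\|z\|_{H^1(\Omega)}\le C\|\nabla z\|_{L^2(\tN,g)}
\end{equation}
for compactly supported $z$. By approximation, it also holds when $|z|+r|\nabla z|=O(r^{-q})$.

\subsection{The comparison metric}

Set $V=R_{\bar g}$ on $\Omega$ and $V=2\min\{R_g,0\}$ on $N$. We first solve \eqref{eq:v}. Let $z$ be the decaying solution of $-\Delta_gz=1_\Omega$. For $t>0$,
\[
\int_{\tN}|\nabla(z-t)_+|^2\,d\mu_g=\int_\Omega(z-t)_+\,d\mu_g .
\]
By \eqref{eq:kappa}, the Sobolev inequality on $\Omega$, and Stampacchia's iteration, $z\le C$ on $\Omega$. The maximum principle extends this bound to $\tN$. The function $V1_N$ is bounded independently of $j$ and supported in a shrinking collar, so its potential tends to zero uniformly. Thus $\|(-\Delta_g)^{-1}|V|\|_{L^\infty}\le C\epsilon$ for large $j$. A Neumann series now gives a solution of \eqref{eq:v} with $|v-1|\le C\epsilon$. Let $\mu=v\,d\mu_g$, and let $F$ be the graph map.

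On the background, solve $2\Delta_{\bar g}\bar v=R_{\bar g}\bar v$ with $\|\bar v-1\|_{C^{2,\alpha}_{-q}}\le C\epsilon$. For $O\in O(n)$, Theorem~\ref{th:graph}(b) gives a graph map $Y_O=Ox+Z_O$ of $(\R^n,\bar g,\bar v\,d\mu_{\bar g})$, formed with the linear functions $\theta(Ox)^a$. The map $Z_O$ depends smoothly on $(\bar g,\bar v,O)$ and vanishes for the Euclidean pair. Therefore
\begin{equation}\label{eq:Y}
\|Z_O\|_{C^{3,\alpha}_{1-q}}\le C\epsilon,\qquad\|Z_O-Z_{O'}\|_{C^{3,\alpha}_{1-q}}\le C\epsilon|O-O'| .
\end{equation}
In particular, each $Y_O$ is a diffeomorphism. Choose $(O,b)\in O(n)\times\R^n$ to minimize
\begin{equation}\label{eq:fit}
\big\|\min\{1,\ |F-b-Y_O|+|\partial(F-Y_O)|\}\big\|_{L^2(\Omega)} .
\end{equation}
A minimizer exists, since \eqref{eq:fit} is continuous and takes its largest value for all large $|b|$.

Replace $F$ by $F-b$, and \emph{use $Y_O$ as the coordinates on the background from now on}. We regard $\Omega$ as a subset both of $\tN$ and of this copy of $\R^n$, and denote its points by $x$. The bounds on $\bar g,\bar u,\bar v$ and the Poincar\'e constant of $\Omega$ remain uniform. Define on $\R^n$
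\[
\bar\Theta=(\bar g,\bar v),\qquad\lambda=\bar v-\bar u,\qquad\sigma=R_{\bar g}\sqrt{\det\bar g},\qquad
T=-\sqrt{\det\bar g}\,\big(L_{\bar g}^*\bar u+\tfrac12\bar uR_{\bar g}\bar g\big),
\]
with the indices of $T$ raised. Both $\sigma$ and $T$ vanish outside $\Omega$ and are bounded by $C\epsilon$. In formulas written in the coordinates $y$ on $\cU$, these quantities are evaluated at $y=F$. On $\cU$, set
\[
\xi=(h,k)=\Theta-\bar\Theta(y).
\]

Fix smooth cutoffs $\chi(\Theta)$ and $\psi(\Theta)$ with values in $[0,1]$. We require that $\chi=1$ for $|\Theta-\Theta_0|\le\frac18$ and $\chi=0$ for $|\Theta-\Theta_0|\ge\frac14$. We require that $\psi=1$ for $|\Theta-\Theta_0|\le\frac14$ and $\psi=0$ for $|\Theta-\Theta_0|\ge\frac12$. Extend both by zero to $\tN$. Put
\[
\hat\Theta=(\hat G,\hat v)=\Theta-\chi\,(\bar\Theta-\Theta_0),\qquad\hat g=\hat G+\theta^2\gE,\qquad\hat\mu=\varrho(\hat\Theta)\,dy .
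\]
Off $\supp\chi$ the pair $(\hat g,\hat\mu)$ equals $(g_n,\mu)$, so it extends to an asymptotically flat pair on $\tN$.

Near infinity $\hat\Theta=\Theta-\bar\Theta+\Theta_0$. In the chart $F$, the integrand defining $\fm$ is linear in $\partial\Theta$ up to $O(r^{-2q-1})$. Applying \eqref{eq:onshell} to $g$ and to $\bar g$, we obtain
\begin{equation}\label{eq:massdiff}
\fm(\hat g,\hat\mu)=c_n\big(\madm(g)-\madm(\bar g)\big)-\int_\Omega\sigma\,(v-\bar v)\,dx+o(1).
\end{equation}

\subsection{The scalar curvature of the comparison metric}

For an arbitrary field $\Theta(y)$, define
\[
\mathcal S[\Theta]=S\big(G+\theta^2\gE,\varrho(\Theta)dy\big)\,\varrho(\Theta),\qquad\mathcal R[\Theta]=R_G\sqrt{\det G},
\]
and
\[
\mathcal L[\Theta]=\mathcal S[\hat\Theta]-\mathcal S[\Theta]+Q_\Theta(\partial\Theta)+\chi\lambda\,\mathcal R[\Theta].
\]
For the field that comes from $g$, \eqref{eq:onshell} gives on $\cU$
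\begin{equation}\label{eq:Shat}
S(\hat g,\hat\mu)\,d\hat\mu=\mathcal L\,dy+\big((R_g-V)v-\chi\lambda R_g\big)\,d\mu_g .
\end{equation}
Off $\supp\chi$, the left side equals $(R_g-V+e)v\,d\mu_g$.

\begin{lemma}\label{le:point}
There is a $C^1$ vector field $J$ on $\cU$, vanishing off $\supp\chi$, such that
\[
|J|\le C\epsilon\jy^{-q}\psi^2\big(|\partial\xi|+\jy^{-1}|\xi|\big)
\]
and
\[
\mathcal L\ge\partial_iJ^i+\chi\,(\lambda\sigma+T\cdot h-\sigma k)+c\big(\psi^2|\partial\xi|^2+|\partial\psi|^2\big)-C\epsilon\jy^{-2}\psi^2|\xi|^2 .
\]
\end{lemma}

\begin{proof}
Write $\mathcal L=\mathcal P+\chi Q_\Theta(\partial\xi)+(1-\chi)Q_\Theta(\partial\Theta)$, and put $\omega=\epsilon\jy^{-q}$. We will use that $\chi=1$ for $|\xi|\le\frac1{16}$. Thus $1-\chi$ and the $\Theta$-derivative of $\chi$ are $O(|\xi|^2)$.

The form $Q_\Theta$ is uniformly positive on $\supp\psi$. Moreover $|\partial\bar\Theta|\le C\omega\jy^{-1}$, and $\partial\psi=0$ on $\supp\chi$. Hence
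\begin{equation}\label{eq:Qlower}
\chi Q_\Theta(\partial\xi)+(1-\chi)Q_\Theta(\partial\Theta)\ge c\big(\psi^2|\partial\xi|^2+|\partial\psi|^2\big)-C\omega^2\jy^{-2}\psi^2|\xi|^2 .
\end{equation}

The remainder $\mathcal P$ vanishes off $\supp\chi$. It also vanishes if $p:=(\bar\Theta-\Theta_0,\lambda)$ is identically zero. Both $\mathcal S$ and $\mathcal R$ are sums of a term linear in $\partial^2\Theta$ and a term quadratic in $\partial\Theta$, with coefficients smooth in $\Theta$. Therefore
\[
\mathcal P=a_2(y,\xi)\,\partial^2\xi+b(y,\xi)(\partial\xi,\partial\xi)+a_1(y,\xi)\,\partial\xi+a_0(y,\xi).
\]
Here $a_2$ and $b$ are smooth functions of $(p,\xi)$ that vanish at $p=0$. The coefficient $a_1$ is linear in $\partial p$, and $a_0$ consists of terms linear in $\partial^2p$ or quadratic in $\partial p$. Consequently
\[
|b|\le C\omega,\qquad|\partial_y^ia_l|\le C\omega\jy^{l-2-i}\quad(0\le i\le l\le 2),
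\]
and the same bounds hold for their $\xi$-derivatives. With $a_1'=a_1-\partial_ya_2$, we get
\[
\mathcal P=\partial(a_2\,\partial\xi)+a_1'\,\partial\xi+a_0+O(\omega\psi^2|\partial\xi|^2).
\]
Replace $a_1'(y,\xi)$ by $\chi a_1'(y,0)$, and replace $a_0$ by $\chi$ times its first-order Taylor polynomial in $\xi$. Then write $\chi a_1'(y,0)\partial\xi$ as a divergence plus lower-order terms, using $|\partial\chi|\le C|\xi|(|\partial\xi|+\omega\jy^{-1})$. With $J=a_2\,\partial\xi+\chi a_1'(y,0)\xi$, this gives
\begin{equation}\label{eq:Pexp}
\mathcal P=\partial_iJ^i+\chi\big(P_0(y)+P_1(y)\cdot\xi\big)+O\big(\omega\psi^2(|\partial\xi|^2+\jy^{-2}|\xi|^2)\big).
\end{equation}

It remains to identify $P_0$ and $P_1$. Formula \eqref{eq:Pexp} holds for all fields. Apply it to $\bar\Theta+t\xi$ with $\xi\in C_c^\infty(\R^n)$ and $t$ small, so that $\hat\Theta=\Theta_0+t\xi$. We find that $P_0=\mathcal L[\bar\Theta]$ and that $\int P_1\cdot\xi$ is the first variation of $\int\mathcal L$.

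Since $\mathcal S[\Theta_0]=0$ and $\mathcal S[\bar\Theta]=Q_{\bar\Theta}(\partial\bar\Theta)$, we have $P_0=\lambda\sigma$. The first variation of $\int\mathcal S$ at the constant field $\Theta_0$ is zero. Applying \eqref{eq:SY} to the functions $\theta y^a$ gives, for every field,
\[
\mathcal S[\Theta]-Q_\Theta(\partial\Theta)=v\,\mathcal R[\Theta]-\varrho\sum_a\cH_a^2+(\text{a divergence}),
\]
and each $\cH_a$ vanishes at $\bar\Theta$. Hence
\[
\int P_1\cdot\xi\,dy=\frac d{dt}\Big|_{t=0}\int(\lambda-\bar v-tk)\,\mathcal R[\bar\Theta+t\xi]\,dy=\int(T\cdot h-\sigma k)\,dy,
\]
because $\lambda-\bar v=-\bar u$. Adding \eqref{eq:Qlower} and \eqref{eq:Pexp} proves the lemma.
\end{proof}

The same expansion shows that $\mathcal L=O(r^{-2q-2})$ at infinity, so $S(\hat g,\hat\mu)$ is integrable. Let $w$ be the function given by Lemma~\ref{le:pmt} for $(\hat g,\hat\mu)$. Define the finite energy
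\[
E=\int_{\cU}\Big(\psi^2|\partial w|^2+w^2\big(\psi^2|\partial\xi|^2+|\partial\psi|^2\big)\Big)\,dy .
\]
Let $z$ be Lipschitz, vanish off $\supp\psi$, and satisfy $z=O(r^{-q})$. Since $\partial_i(y^i\jy^{-2})\ge(n-2)\jy^{-2}$, integration by parts on $\cU$ gives Hardy's inequality
\[
\int_\cU\jy^{-2}z^2\,dy\le C\int_\cU|\partial z|^2\,dy .
\]
No injectivity of $F$ is needed here. Taking $z=\psi w|\xi|$ and $z=\psi w\min\{1,|w-1|\}$, we obtain
\begin{equation}\label{eq:hardy}
\int_\cU\jy^{-2}\psi^2w^2\big(|\xi|^2+\min\{1,|w-1|\}^2\big)\,dy\le CE .
\end{equation}

\begin{proposition}\label{pr:mass}
We have $c_n\big(\madm(g)-\madm(\bar g)\big)\ge cE+I-o(1)$, where
\[
I=\int_\Omega\sigma\,(v-\bar v)\,dx-\int_\Omega w^2\chi\,\lambda(F)\,\sigma\,dx+\int_\cU w^2\chi\,(\lambda\sigma+T\cdot h-\sigma k)\,dy .
\]
\end{proposition}

\begin{proof}
On $N$ we have $R_g-V=|R_g|$ and $v\ge|\lambda|$, so the last term of \eqref{eq:Shat} is nonnegative. On $\Omega$ that term equals $-\chi\lambda(F)\sigma\,dx$. Multiply \eqref{eq:Shat} by $w^2$, integrate, and use Lemma~\ref{le:point}. Since $J=O(r^{-2q-1})$, \eqref{eq:hardy} gives
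\[
\Big|\int_\cU w^2\,\partial_iJ^i\,dy\Big|\le2\int_\cU w|J||\partial w|\,dy\le C\epsilon E .
\]
The last term in Lemma~\ref{le:point} also contributes at most $C\epsilon E$, by \eqref{eq:hardy}. Finally, $\int|\nabla w|_{\hat g}^2\,d\hat\mu\ge c\int\psi^2|\partial w|^2dy$. The claim follows from Lemma~\ref{le:pmt} and \eqref{eq:massdiff}.
\end{proof}

\subsection{The graph map on $\Omega$}

The remainder $I$ contains terms that are linear in $\xi$. To show that they cancel, we first prove that $F$ is close to the identity on $\Omega$.

Let $\tau=10^{-3}$ and $\zeta=\zeta_0\big(|\xi|^2+(w-1)^2\big)$, where $\zeta_0$ is a cutoff equal to $1$ on $[0,\tau]$ and to $0$ on $[2\tau,\infty)$. Extend $\zeta$ by zero to $\tN$. It equals $1$ near infinity, and on its support $\chi=1$ and $\frac12\le w\le\frac32$. Each of the functions
\[
z=1-\zeta,\qquad\zeta\xi,\qquad\zeta(w^2-1),\qquad\psi\,(w-2)_+
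\]
has Dirichlet energy at most $CE$. By \eqref{eq:kappa}, each satisfies
\begin{equation}\label{eq:cut}
\|\nabla z\|_{L^2(\tN)}^2+\|z\|_{L^2(\Omega)}^2\le CE .
\end{equation}
On $\Omega$, set
\[
D(x)=F(x)-x,\qquad\delta=\min\{1,|D|+|\partial D|\},\qquad d=\|\delta\|_{L^2(\Omega)}.
\]

\begin{lemma}\label{le:fit}
$d^2\le CE$.
\end{lemma}

\begin{proof}
Put $\eta=E^{1/2}+\epsilon d$. On $\Omega\cap\supp\zeta$, the matrix $\partial F$ and its inverse are bounded, and
\begin{equation}\label{eq:pull}
\bar g(x)=\partial F^{\mathsf T}\big(\bar g(F)+h\big)\partial F .
\end{equation}
This identity and the transformation law for Christoffel symbols give
\[
|\partial F^{\mathsf T}\partial F-\mathrm{Id}|\le C(|\xi|+\epsilon\delta),\qquad|\partial^2F|\le C(|\partial\xi|+|\xi|+\epsilon\delta).
\]
Here we used that $\bar g-\gE$ and the Christoffel symbols of $\bar g$ are $O(\epsilon)$ in $C^1$.

By \eqref{eq:cut} and the second estimate, $\|\partial(\zeta\,\partial F)\|_{L^2(\Omega)}\le C\eta$. By the Poincar\'e inequality, $\zeta\,\partial F$ is within $C\eta$ of its mean in $L^2(\Omega)$. By the first estimate, this mean is within $C\eta$ of some $P\in O(n)$. Thus
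\[
\|\zeta(\partial F-P)\|_{L^2(\Omega)}\le C\eta .
\]

Let $b'^a$ be a median of $(F-Px)^a$ on $\Omega$. Each function $\zeta\min\{1,(F-Px-b')^a_\pm\}$ vanishes on at least half of $\Omega$, and its gradient has $L^2$-norm at most $C\eta$. So its $L^2$-norm is at most $C\eta$. Using \eqref{eq:cut} for $1-\zeta$, we conclude that
\[
\big\|\min\{1,|F-Px-b'|+|\partial F-P|\}\big\|_{L^2(\Omega)}\le C\eta .
\]
In particular, $|P-\mathrm{Id}|\le C(\eta+d)$.

By \eqref{eq:Y}, in the present coordinates $Y_{PO}$ differs from $Px$ by $O(\epsilon|P-\mathrm{Id}|)$ in $C^1(\overline\Omega)$. Since $(O,b)$ minimizes \eqref{eq:fit}, it follows that
\[
d\le C\big(\eta+\epsilon|P-\mathrm{Id}|\big)\le C\big(E^{1/2}+\epsilon d\big).
\]
We absorb the last term.
\end{proof}

\subsection{Cancellation of the linear terms}

\begin{lemma}\label{le:I}
$|I|\le C\epsilon E$.
\end{lemma}

\begin{proof}
\emph{Step 1: most points near $\Omega$ have one relevant preimage.}
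Let $K\subset\R^n$ be a ball of uniformly bounded size that contains the closed unit neighborhood of $\Omega$. Let $\cG=\{|\xi|^2+(w-1)^2\le\tau\}\subset\cU$. By \eqref{eq:hardy},
\begin{equation}\label{eq:bad}
\int_{F^{-1}(K)\setminus\cG}\psi^2w^2\,dy\le CE .
\end{equation}
For a Lipschitz function $z$ vanishing off $\supp\psi$, define
\[
z^\sharp(y)=\Big(\sum_{F(x)=y}z_+(x)^2\Big)^{1/2}-\Big(\sum_{F(x)=y}z_-(x)^2\Big)^{1/2}.
\]
The map $F$ is proper and is a local diffeomorphism near $\supp\psi$. Hence $z^\sharp$ is locally Lipschitz, and Cauchy--Schwarz gives
\[
\int_{\R^n}|\partial z^\sharp|^2\,dy\le2\int_\cU|\partial z|^2\,dy .
\]
Since $\zeta^\sharp=1$ near infinity, Hardy's inequality on $\R^n$ gives $\|\zeta^\sharp-1\|_{L^2(K)}^2\le CE$.

Let $\mathcal N(y)$ be the number of points of $\cG$ over $y$. By \eqref{eq:bad}, $\int_K|(\zeta^\sharp)^2-\mathcal N|\le CE$. Hence $\int_K(\sqrt{\mathcal N}-1)^2\le CE$. For nonnegative integers, $|\mathcal N-1|\le6(\sqrt{\mathcal N}-1)^2$. Therefore
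\begin{equation}\label{eq:count}
\int_K|\mathcal N-1|\,dy\le CE .
\end{equation}

Let $K_1$ be the set of $y\in K$ such that $\mathcal N(y)=1$ and $\zeta$ vanishes at all other points over $y$. Put
\[
\cG_1=\cG\cap F^{-1}(K_1),\qquad\Omega_1=\{x\in\Omega\cap\cG_1:\ |D|+|\partial D|\le1\}.
\]
Then $F:\cG_1\to K_1$ is a bijection, and
\begin{equation}\label{eq:small}
|K\setminus K_1|+\int_{F^{-1}(K)\setminus\cG_1}\psi^2w^2\,dy+\int_{\Omega\setminus\Omega_1}(1+\psi^2w^2)\,dx\le CE .
\end{equation}
The first two terms are bounded by \eqref{eq:bad} and \eqref{eq:count}. For the third, the subsets of $\Omega$ on which $\zeta<\frac12$ or $|D|+|\partial D|>1$ have measure at most $CE$, by \eqref{eq:cut} and Lemma~\ref{le:fit}. The rest of $\Omega\setminus\Omega_1$ lies in $F^{-1}(K)\setminus\cG_1$ and has $\psi w\ge\frac12$, so it is controlled by the second term. Finally, $\psi^2w^2\le8+2\psi^2(w-2)_+^2$, and \eqref{eq:cut} applies.

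\emph{Step 2: transfer to $\Omega_1$.}
Let $a$ be a bounded function on $\R^n$ that vanishes outside $\Omega$. Let $z$ be $1$, or $w^2-1$, or a component of $\xi$. We claim that
\begin{equation}\label{eq:transfer}
\Big|\int_{\cG_1}a(F)\,z\,dy-\int_{\Omega_1}a\,z\,dx\Big|\le C\|a\|_{L^\infty}E .
\end{equation}
For $z=1$ this follows from \eqref{eq:small}. Otherwise let $Z=(\zeta z)^\sharp$. Then $Z\circ F=z$ on $\cG_1$, the function $Z$ is bounded on $K_1$, and $\|\partial Z\|_{L^2}^2\le CE$.

Let $\mathcal M$ be the Hardy--Littlewood maximal function of $|\partial Z|$. We use the pointwise inequality (see~\cite{Hajlasz})
\[
|Z(y)-Z(y')|\le C|y-y'|\big(\mathcal M(y)+\mathcal M(y')\big).
\]
On $\Omega_1$, the map $F$ is injective and its Jacobian is bounded below. So
\[
\int_{\Omega_1}|z-Z|\,dx=\int_{\Omega_1}|Z\circ F-Z|\,dx\le Cd\,\|\mathcal M\|_{L^2}\le CE .
\]
The first integral in \eqref{eq:transfer} equals $\int_{K_1}aZ\,dy$. By \eqref{eq:small}, we may restrict both integrals to $\Omega_1\cap K_1$, and the claim follows.

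\emph{Step 3: diffeomorphism invariance.}
By \eqref{eq:small}, we may restrict the integrals in $I$ to $\Omega_1$ and $\cG_1$, at a cost of $O(\epsilon E)$. By \eqref{eq:hardy}, the terms containing $(w^2-1)\xi$ are also $O(\epsilon E)$. Applying \eqref{eq:transfer} and recalling that $k=v-\bar v(F)$, we obtain
\[
I=\int_{\Omega_1}\Big(\sigma\big(\bar v(F)-\bar v\big)-w^2\sigma\big(\lambda(F)-\lambda\big)+T\cdot h\Big)\,dx+O(\epsilon E).
\]
On $\Omega_1$, \eqref{eq:pull} gives $h=-\mathcal L_D\bar g+O(\delta^2)$, where $\mathcal L_D$ is the Lie derivative. Taylor's formula, \eqref{eq:cut}, Lemma~\ref{le:fit}, and $\bar v-\lambda=\bar u$ now give
\begin{equation}\label{eq:gauge}
I=\int_{\Omega_1}\big(\sigma\,D(\bar u)-T\cdot\mathcal L_D\bar g\big)\,dx+O(\epsilon E).
\end{equation}

For every $C^1$ vector field $D'$ on $\overline\Omega$,
\begin{equation}\label{eq:bianchi}
\int_\Omega\big(\sigma\,D'(\bar u)-T\cdot\mathcal L_{D'}\bar g\big)\,dx=0 .
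\end{equation}
To see this, extend $D'$ to $\R^n$ with compact support. The identity expresses the invariance of $\int\bar uR_{\bar g}\,d\mu_{\bar g}$ under simultaneous pullback of $\bar g$ and $\bar u$. It holds for smooth data, and in general by approximation. The integral may be restricted to $\Omega$ because $\sigma$ and $T$ vanish elsewhere.

Take $D'=\zeta\,\beta(|D|)D$, where $\beta$ is a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Then $D'$ agrees with $D$ to first order on $\Omega_1$, and
\[
\int_{\Omega\setminus\Omega_1}\big(|D'|+|\partial D'|\big)\,dx\le C\int_{\Omega\setminus\Omega_1}\big(1+|\partial\zeta|\big)\,dx\le CE
\]
by \eqref{eq:small} and \eqref{eq:cut}. Subtracting \eqref{eq:bianchi} from \eqref{eq:gauge} proves the lemma.
\end{proof}

\subsection{The inequality and the case of equality}\label{se:end}

\begin{proof}[Proof of Theorem~\ref{Th:global}]
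We restore the index $j$. For small $\epsilon$, Proposition~\ref{pr:mass} and Lemma~\ref{le:I} give
\[
c_n\big(\madm(g)-\madm(\bar g)\big)\ge cE_j-o(1).
\]
Letting $j\to\infty$ proves the inequality.

Suppose that the masses are equal, so that $E_j\to0$. Let $\Psi_j=Y_{O_j}^{-1}\circ F_j$, a map from $\tN$ to the original copy of $(\R^n,\bar g)$. By \eqref{eq:cut} and the Sobolev inequality of the fixed manifold $\tN$, after passing to a subsequence, $\zeta_j\to1$ and $\zeta_j\xi_j\to0$ almost everywhere. Hence $\Psi_j^*\bar g\to g$ almost everywhere. By Lemma~\ref{le:fit}, we may also assume that $\Psi_j\to\mathrm{id}$ almost everywhere on $\Omega$.

The metrics $g^{(j)}$ are uniformly Lipschitz. The transformation law for Christoffel symbols therefore bounds $\zeta_j\,d\Psi_j$ in $L^\infty\cap H^1_{\mathrm{loc}}$, and a subsequence converges almost everywhere.

Let $\Psi_j^L$ be the componentwise truncation of $\Psi_j$ at $\pm L$. Since $\nabla\zeta_j\to0$ in $L^2$, a diagonal subsequence of $\zeta_j\Psi_j^L$ converges almost everywhere and weakly in $H^1_{\mathrm{loc}}$, for every integer $L$. The limits have Lipschitz constants independent of $L$, and they are the identity on $\Omega$ for large $L$. It follows that $\Psi_j$ converges almost everywhere to a Lipschitz map $\Psi$, with
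\[
\Psi|_\Omega=\mathrm{id},\qquad d\Psi=\lim\zeta_j\,d\Psi_j\in H^1_{\mathrm{loc}},\qquad\Psi^*\bar g=g .
\]
Differentiating the last identity gives the transformation law for Christoffel symbols. Thus $\Psi$ is $C^{1,1}$, and it is $C^{3,\alpha}$ on $N$. It is a local isometry of the complete manifold $\tN$ into $(\R^n,\bar g)$, hence a covering map, hence a diffeomorphism. Its restriction to $N$ is the required isometry. The converse is clear.
\end{proof}

\section{Existence of weighted minimal graphs}\label{se:graph}

We now prove Theorem~\ref{th:graph}. For the unweighted equation, see also~\cite[Theorem~3.1]{WZ}. We use two results on the minimal surface equation over a Riemannian manifold~\cite{Spruck}. The Dirichlet problem is uniquely solvable on a compact mean convex domain. Also, the gradient of a solution at the center of a ball is bounded in terms of its oscillation and the local geometry.

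Both results apply to $\cH(\varphi)=0$. Indeed, this is the minimal surface equation for $S^1$-invariant functions on $(\tN\times S^1,g+e^{-2f}dt^2)$, and uniqueness preserves the invariance. The estimates involve only two derivatives of the metric, so they extend to $C^{2,\alpha}$ coefficients by approximation.

\begin{proof}[Proof of Theorem~\ref{th:graph}]
We begin with (b). The map $(g,\varrho,\ell,z)\mapsto\cH(\ell+z)$ is smooth, for $z\in C^{3,\alpha}_{1-q}(\R^n)$, with values in $C^{1,\alpha}_{-1-q}(\R^n)$. At a constant pair and $z=0$ it vanishes, and its $z$-derivative is a constant-coefficient elliptic operator. For $n\ge4$ we have $2-n<1-q<0$, so this operator is an isomorphism. For $n=3$ we have $0<1-q<\frac12$, and it is an isomorphism on $\{z(0)=0\}$; see~\cite{Bartnik86}. The implicit function theorem proves (b).

For (a), assume that $g_\infty=\gE$. Cut off $(g,\mu)$ to the constant pair inside a large sphere, and rescale. Part (b) then gives a solution $\varphi_0$ on the end with $\varphi_0-\ell\in C^{3,\alpha}_{1-q}$.

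We construct barriers on $\{r>R\}$, with $R$ large. Put
\[
s=n-\tfrac32,\qquad t=(R/r)^s,\qquad W_0=(1-t^2)^{-1/2},\qquad b(r)=\int_r^\infty tW_0\,dr .
\]
Then $b$ is bounded, $b=O(r^{1-s})$, $b'(R)=-\infty$, and $b''=stW_0^3/r$. For $\varphi=\varphi_0\pm b$, write
\[
W\cH(\varphi)=a^{ij}\nabla_{ij}\varphi-\langle\nabla f,\nabla\varphi\rangle,\qquad a^{ij}=g^{ij}-X^iX^j .
\]
For large $R$, the following hold uniformly in $r>R$:
\begin{gather*}
W=W_0\,(1+O(\theta)),\qquad a^{ij}\nabla_{ij}r=\frac{n-1+O(\theta)}r,\\
a(dr,dr)=\frac{|dr|^2+|dr\wedge d\varphi_0|^2}{W^2}=\frac{1+O(\theta)}{W_0^2}.
\end{gather*}
So the Hessian of $b$ contributes $\pm\big(s-(n-1)+O(\theta)\big)t/r$ to $\cH(\varphi)$.

The remaining terms are $W^{-1}\big(a^{ij}\nabla_{ij}\varphi_0-\langle\nabla f,\nabla\varphi\rangle\big)$. As a function of $d\varphi$, this expression has size and Lipschitz constant $O(r^{-1-q})$, and it vanishes at $d\varphi=d\varphi_0$. It is therefore $O(tr^{-1-q})$. Hence
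\[
\pm\cH(\varphi_0\pm b)=\big(-\tfrac12+O(\theta)+O(r^{-q})\big)\frac tr<0
\]
when $\theta=\theta(n)$ is small and $R$ is large.

Large coordinate spheres $S_j$ have positive weighted mean curvature. Let $\varphi_j$ solve the equation inside $S_j$, with boundary values $\varphi_0$. Consider the maximum of $\pm(\varphi_j-\varphi_0)-b$ on $\{R\le r\le j\}$. It cannot occur in the interior, by the comparison principle. It cannot occur on $S_R$, because $b'(R)=-\infty$. Thus $|\varphi_j-\varphi_0|\le b$ on this annulus, and the maximum principle bounds $\varphi_j$ inside $S_R$.

By the gradient and Schauder estimates, a subsequence converges to a global solution $\varphi$ with $|\varphi-\varphi_0|\le b$ on the end. The same estimates on rescaled annuli bound $\varphi$ in $C^{3,\alpha}_1$. The difference $\varphi-\varphi_0$ solves a linear elliptic equation with uniformly $C^{1,\alpha}$ coefficients on these annuli. So it lies in $C^{3,\alpha}_{1-s}\subset C^{3,\alpha}_{1-q}$.
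\end{proof}

\section{No-horizon conditions and Bartnik mass minimization}\label{se:bartnik}

For an extension $(N,g)$, let $\mathcal A(g)$ be the infimum of the perimeters of the bounded subsets of $\Omega\cup_\Sigma N$ that contain $\Omega$. Condition (O) says that $\mathcal A(g)=|\Sigma|_\gamma$. We first show that an extension with small mass and small $\kappa$ has small $\mathcal A$. This is the only step in which a fill-in of nonnegative scalar curvature is used.

\begin{proposition}\label{pr:area}
Suppose that $(\gamma,H)$ admits a fill-in and that $\frac12\gamma_0\le\gamma\le2\gamma_0$. Then every extension with $\madm(g)+\kappa(g)<1$ satisfies
\[
\mathcal A(g)\le C\big(\madm(g)+\kappa(g)\big)^{1/2},\qquad C=C(\Omega).
\]
\end{proposition}

\begin{proof}
Glue the fill-in to $N$ by Lemma~\ref{le:corner}, and take $V=2\min\{R_{g^{(j)}},0\}$. As in Section~\ref{se:main}, \eqref{eq:v} is solvable for large $j$, and now $v\to1$ uniformly. By \eqref{eq:onshell} and Lemma~\ref{le:pmt}, there is $w$ with
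\[
\int\big(3|\nabla w|_{g_n}^2+ew^2\big)\,d\mu\le c_n\madm(g)+o(1).
\]
In particular $\madm(g)\ge0$. Fix $t$ with $\madm(g)+\kappa(g)<t<1$, take $j$ large, and put $\zeta=\zeta_0\big(|\Theta-\Theta_0|^2+(w-1)^2\big)$. Since $Q_\Theta$ is positive definite, $\int|\nabla\zeta|^2\le Ct$.

Let $z\ge0$ be Lipschitz on $N$, with compact support contained in $\supp\zeta$. Extend it by zero and sum it over the fibers of $F$. The Euclidean Sobolev inequality for functions of bounded variation gives
\begin{equation}\label{eq:BV}
\Big(\int_Nz^{\frac n{n-1}}\Big)^{\frac{n-1}n}\le C\Big(\int_N|\nabla z|+\int_\Sigma z\Big).
\end{equation}

By the definition of $\kappa$, there is a compactly supported $\phi\ge0$ on $\Omega\cup_\Sigma N$ with $\int_\Omega\phi^2=|\Omega|$ and Dirichlet energy at most $Ct$. The Poincar\'e and trace inequalities on $\Omega$ give $\|\phi-1\|_{L^2(\Sigma)}^2\le Ct$. On $N$, set $\eta=\zeta\,(1-2\phi)_+$. Then $\eta=1$ near infinity, and
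\[
\int_N|\nabla\eta|^2\le Ct,\qquad|\Sigma\cap\{\eta>0\}|\le Ct .
\]
Let $B=\int_N(\eta(1-\eta))^{\frac{2n}{n-2}}$, which is finite. Applying \eqref{eq:BV} to $z=(\eta(1-\eta))^{\frac{2(n-1)}{n-2}}$ gives
\[
B^{\frac{n-1}n}\le C\big(B^{1/2}t^{1/2}+t\big),
\]
so $B\le C$. By Cauchy--Schwarz, $\int_{\{1/4<\eta<3/4\}}|\nabla\eta|\le Ct^{1/2}$. By the coarea formula, for some $s\in(\frac14,\frac34)$ the bounded set $\Omega\cup\{\eta<s\}$ has perimeter at most $Ct^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:bartnik}]
We first show that an admissible extension satisfies $\mathcal A(g)\ge a$ for some $a=a(\Omega)>0$. Under (O) this is immediate.

Under (H), fix a ball $B$ with closure in $\Omega$. Suppose that some bounded set containing $\Omega$ has perimeter less than $a$. Minimize perimeter in $(\Omega,g_\Omega)\cup N$ among the sets that contain $B$ and lie inside a very large coordinate sphere. Near both obstacles the metric is $C^1$-close to the Euclidean metric. If the boundary of the minimizer met either obstacle, the lower density estimate for almost minimizers~\cite{Maggi} would bound its perimeter below by a constant depending only on $B$. For smaller $a$, this boundary avoids both obstacles. It is then a horizon, contrary to (H).

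Next, $|\madm(\bar g)|\le C\epsilon$, because $\bar g$ is scalar flat and $C\epsilon$-close to $\gE$. Suppose that an admissible extension has $\madm(g)\le\madm(\bar g)$. For small $\epsilon$, Proposition~\ref{pr:area} gives $\kappa(g)\ge\kappa_0$, where $\kappa_0>0$ depends only on $\Omega$. After decreasing $\epsilon$, Theorem~\ref{Th:global} shows that $(N,g)$ is isometric to $(M,\bar g)$ by a map fixing $\Sigma$.

It remains to check that $\bar g$ is admissible. In case (1), pull back $g_\Omega$ by a diffeomorphism that fixes $\Sigma$ and is $C\epsilon$-close to the identity in $C^2$, chosen so that the unit normals of $g_\Omega$ and $\bar g$ agree. The glued metric $g'$ on $\R^n$ is then Lipschitz, with $|g'-\gE|+(1+r)|\partial g'|\le C\epsilon$. For small $t>0$, the dilation $x\mapsto(1-t)x$ shrinks all $g'$-lengths by a factor of at most $1-t/2$. Hence there is no horizon, and indeed no closed minimal hypersurface.

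In case (2), the large coordinate spheres and the parallel hypersurfaces in a fixed collar of $\Sigma$ are mean convex for $\bar g$. So there is a set $U\supset\Omega$ of least $\bar g$-perimeter, and it lies in a fixed ball. As $\epsilon\to0$, every $L^1$-limit of such sets has Euclidean perimeter at most $|\Sigma|_{\gamma_0}$, and thus equals $\Omega$. By the density estimates, $U\setminus\Omega$ lies in the collar for small $\epsilon$. The divergence theorem for the unit normal of the mean convex foliation shows that the perimeter of $U$ is at least $|\Sigma|_\gamma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Co:small}]
After rescaling by $r^{-2}$, the metric on $B_r(p)$ converges smoothly to the Euclidean unit ball in normal coordinates. So both parts of Theorem~\ref{Th:bartnik} apply. For $n=3$, the displayed expansion is the mass of the static extension~\cite[Corollary~1.18]{Wiygul}; see also~\cite{HW}.
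\end{proof}

We end by noting that, far from Euclidean data, a static extension satisfying (O) need not be a minimizer. The example only combines known constructions.

\begin{example}\label{ex:ZV}
Let $0<m<1$. In prolate spheroidal coordinates $s>1$, $|t|\le1$, the Zipoy--Voorhees static vacuum solution of mass $m$ is given by $u^2=\big(\frac{s-1}{s+1}\big)^m$ and
\[
u^2g=\frac{(s^2-1)^{m^2}}{(s^2-t^2)^{m^2-1}}\Big(\frac{ds^2}{s^2-1}+\frac{dt^2}{1-t^2}\Big)+(s^2-1)(1-t^2)\,d\phi^2 .
\]
The sphere $\Sigma_s$ of constant $s$ has area element
\[
(s-1)^{(1-m)^2/2}(s+1)^{(1+m)^2/2}(s^2-t^2)^{(1-m^2)/2}\,dt\,d\phi .
\]
This increases with $s$, so the spheres $\Sigma_s$ are mean convex and outward minimizing. Their areas tend to zero as $s\to1$. Along a meridian, the arclength derivative of the radius of the parallels is a negative multiple of $t(s^2-t^2)^{-(1-m^2)/2}$. Hence $\Sigma_s$ has positive Gauss curvature.

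By~\cite[Theorem~2.1]{MS}, the induced metric of $\Sigma_s$ has extensions with minimal boundary, foliated by mean convex spheres, whose masses approach $\sqrt{|\Sigma_s|/16\pi}$. These satisfy (O). For $s$ close to $1$, their mass is less than the mass $m$ of the static exterior of $\Sigma_s$.
\end{example}

\end{document}
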